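\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand\rr{\mathbb{R}}
\newcommand\zz{\mathbb{Z}}
\newcommand\gen{\mathfrak{g}}
\newcommand\MM{\mathcal{M}}
\newcommand\eps{\varepsilon}
\newcommand\jx{\langle x\rangle}

\begin{document}

\title{The Penrose inequality for asymptotically locally hyperbolic spaces via constant mean curvature surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
D.~Lee and A.~Neves used weak inverse mean curvature flow to prove a Penrose inequality for asymptotically locally hyperbolic $3$-manifolds with nonpositive mass aspect. We give a short proof of their theorem, including the equality case, by minimizing area minus a constant multiple of volume. When the conformal infinity has positive genus, the same proof needs no sign condition, and it bounds the mass itself rather than the supremum of the mass aspect.
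\end{abstract}

\section{Introduction}

The Riemannian Penrose inequality says that an asymptotically flat $3$-manifold with nonnegative scalar curvature and a horizon of area $A$ has mass at least $\sqrt{A/16\pi}$. G.~Huisken and T.~Ilmanen \cite{HI} proved it for each component of the horizon by developing a weak inverse mean curvature flow, and H.~Bray \cite{Bray01} proved it for the whole horizon. D.~Lee and A.~Neves \cite{LN} carried the first method over to scalar curvature $R\ge-6$. Our purpose is to prove their theorem without a flow. We begin with their setting.

\begin{defin}
Let $(\hat\Sigma,\hat g)$ be a closed surface of genus $\gen$ and constant curvature $\hat k\in\{1,0,-1\}$, with area $4\pi$ if $\hat k=0$. A connected manifold $M^3$ with a complete $C^2$ metric $g$ is \emph{asymptotically locally hyperbolic} with \emph{conformal infinity} $(\hat\Sigma,\hat g)$ if the complement of a compact set can be identified with $(\rho_0,\infty)\times\hat\Sigma$ so that
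\[ g=b+\rho^{-1}\omega+Q,\qquad b=(\hat k+\rho^2)^{-1}d\rho^2+\rho^2\hat g. \]
Here $Q$ and its first two derivatives are $o(\rho^{-3})$ with respect to $b$, and $\omega$ is a $\rho$-dependent symmetric two-tensor on $\hat\Sigma$, bounded in $C^2$, such that $\frac34\tr_{\hat g}\omega$ converges in $C^2$ to a function $\mu$ on $\hat\Sigma$.\footnote{Radial derivatives are taken with $\rho\partial_\rho$. This convention and the bound on $\omega$ are implicit in \cite{LN}, where they enter the expansion of the Ricci curvature.} We call $\mu$ the \emph{mass aspect}. The \emph{mass} $m$ is the average of $\mu$, and $\bar m=\sup\mu$.
\end{defin}

\begin{defin}
Suppose that $V(r)=\sqrt{r^2+\hat k-2m/r}$ has a largest zero $r_m>0$. The \emph{Kottler space} with infinity $(\hat\Sigma,\hat g)$ and mass $m$ is the metric completion of $(r_m,\infty)\times\hat\Sigma$ with the metric $V^{-2}dr^2+r^2\hat g$.
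\end{defin}

A minimal boundary is \emph{outermost} if no part of it is separated from infinity by other compact minimal surfaces. Set $\gamma=(|\hat\Sigma|/4\pi)^{3/2}=\max\{1,\gen-1\}^{3/2}$.

\begin{thm}[Lee--Neves]\label{LNthm}
Let $(M^3,g)$ be asymptotically locally hyperbolic, with conformal infinity $(\hat\Sigma,\hat g)$ of genus $\gen$, with $R\ge-6$, and with outermost minimal boundary. Suppose that some component $\partial_1M$ of the boundary has genus $\gen$, and let $A$ be its area. If $\bar m\le0$, then
\[ \bar m\ge\frac1\gamma\sqrt{\frac{A}{16\pi}}\left(1-\gen+\frac{A}{4\pi}\right), \]
with equality exactly when $(M,g)$ is isometric to the Kottler space with infinity $(\hat\Sigma,\hat g)$ and mass $\bar m$.
\end{thm}

We deduce this from the following two statements.

\begin{thm}[Positive genus]\label{main}
Let $(M,g)$ and $\partial_1M$ be as in Theorem~\ref{LNthm}, with $\gen\ge1$ and with no condition on $\bar m$. Then
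\begin{equation}\label{penrose}
m\ge\frac1\gamma\sqrt{\frac{A}{16\pi}}\left(1-\gen+\frac{A}{4\pi}\right).
\end{equation}
If equality holds, then $(M,g)$ is isometric to the Kottler space with infinity $(\hat\Sigma,\hat g)$ and mass $m$.
\end{thm}

\begin{thm}[Genus zero]\label{sphere}
Let $(M^3,g)$ be asymptotically locally hyperbolic, with $\gen=0$, $R\ge-6$, and nonempty minimal boundary. Then $\bar m>0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{LNthm}]
Theorem \ref{sphere} rules out $\gen=0$. For $\gen\ge1$ we apply Theorem \ref{main} and use $\bar m\ge m$. Conversely, a Kottler space has $A=|\hat\Sigma|r_m^2$, and equality is the equation $V(r_m)=0$.
\end{proof}

Inequality (\ref{penrose}) was conjectured by P.~Chru\'sciel and W.~Simon \cite{CS}. It is known for graphs \cite{dLG,GWWX}, and for $\gen=1$ there is a Penrose-type inequality with a constant depending on the metric \cite{AHK}. S.~Borghini \cite{Bor} found an elementary proof of the static uniqueness theorem that Lee and Neves deduced from Theorem~\ref{LNthm}. We know of no second proof of Theorem~\ref{LNthm} itself, and Theorem~\ref{main} appears to be new; see \cite{Gra,HW} for recent accounts. Theorem~\ref{sphere} is not new. As noted in \cite{LN}, it is a weak form of the positive mass theorem \cite{BQ,CH,Wang}, and the sharp inequality for $\gen=0$ is the subject of the recent preprint \cite{OAI}. We use none of these results, and prove Theorem~\ref{sphere} directly in Section~\ref{sec.sphere}.

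The idea behind Theorem \ref{main} is as follows. In a Kottler space of positive genus, the mean curvature of the coordinate surfaces \emph{increases} from $0$ to $2$, so each of them minimizes $\text{area}-h\cdot\text{volume}$ for some $h\in[0,2)$. We minimize the same functional in $M$ and obtain nested surfaces $\Sigma_h$ of constant mean curvature $h$. The second variation formula shows that their \emph{Hawking mass}
\[ m_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\pi}}\left(1-\gen-\frac1{16\pi}\int_\Sigma(H^2-4)\right) \]
is nondecreasing in $h$. Since $H$ is prescribed, an upper bound for $m_H(\Sigma_h)$ requires only an upper bound for the area, and a single competitor near infinity provides one. The shape of $\Sigma_h$ never has to be estimated. This replaces the existence and monotonicity theory of the weak flow, its jumps over the other boundary components, and the long-time analysis in \cite{LN}. A covering argument replaces the Meeks--Simon--Yau theorem used there.

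Several ingredients have precedents. D.~Christodoulou and S.-T.~Yau \cite{CY} related the Hawking mass to the stability of constant mean curvature surfaces. Bray \cite{Bray97} proved its monotonicity along isoperimetric surfaces, and our differential inequality is a Legendre dual of his. L.~Ambrozio \cite{Amb} used constant mean curvature foliations to prove the Penrose inequality for perturbations of anti-de Sitter--Schwarzschild space. Our functional is the simplest of M.~Gromov's $\mu$-bubble functionals \cite{Gro}. For $h=2$ it is the brane action used by L.~Andersson, M.~Cai and G.~Galloway \cite{ACG}, whose reduction to a torus, inspired by J.~Lohkamp \cite{Loh}, is the model for Section~\ref{sec.sphere}.

\section{Proof of Theorem \ref{main}}

We rely on two standard facts. The first concerns the \emph{exterior region} $M'$. It is obtained by deleting from $M$ the closure of the union of all compact immersed minimal surfaces, and taking the metric completion of the unbounded component of what remains. By \cite[Lemma 4.1(i)]{HI}, $M'$ has compact minimal boundary and contains no other compact immersed minimal surface. (That lemma does not involve the flow, and it uses the asymptotics only through a mean convex foliation of the end.) Since $\partial M$ is outermost, $\partial M\subset\partial M'$; and if $\partial M'=\partial_1M$, then $M'=M$. So, as in \cite{LN}, we assume throughout this section that
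\begin{equation}\label{exterior}
\text{the interior of $M$ contains no closed immersed minimal surface.}
\end{equation}

The second fact is the basic theory of perimeter minimizers. Let $N$ be a compact Riemannian $3$-manifold with $\partial N=\partial_-N\sqcup\partial_+N$. We compute mean curvature with the normal pointing into $N$ on $\partial_-N$ and out of $N$ on $\partial_+N$. Attach collars to $\partial N$. The \emph{frontier} of a set $\Omega\subset N$ of finite perimeter is the boundary of the union of $\Omega$ with the collar on $\partial_-N$, and $P(\Omega)$ denotes its area. Thus $\emptyset$ has frontier $\partial_-N$, and $N$ has frontier $\partial_+N$. Put
\[ F_h(\Omega)=P(\Omega)-h|\Omega|. \]
At a surface with $H=h$, the second variation of $F_h$ with normal speed $u$ is
\[ I(u)=\int|\nabla u|^2+qu^2,\qquad q=-|\II|^2-\ric(\nu,\nu). \]
If $K$ is the Gauss curvature and $\mathring\II$ is the trace-free part of $\II$, the Gauss equation gives
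\begin{equation}\label{gauss}
q=K+\tfrac34(4-h^2)-\tfrac12\big(R+6+|\mathring{\II}|^2\big).
\end{equation}

\begin{prop}\label{gmt}
Let $h\ge0$, and suppose that $H\le h$ on $\partial_-N$ and $H>h$ on $\partial_+N$.
\begin{enumerate}
\item[(i)] $F_h$ has a minimizer. The frontier of any minimizer is a closed embedded surface with $H=h$. Each of its components satisfies $I(1)\ge0$, and either lies in the interior of $N$ or is a component of $\partial_-N$.
\item[(ii)] If $h_i\to h$ and minimizers of $F_{h_i}$ converge in $L^1$, then the limit minimizes $F_h$, and the frontiers converge in $C^2$ as one-sheeted graphs.
\end{enumerate}
\end{prop}

This is the classical compactness and regularity theory for almost minimizing boundaries, together with the strong maximum principle at $\partial N$. See \cite[Part III]{Mag}, and also \cite{Mor} for Riemannian metrics of low regularity, \cite[Theorem 1.3]{HI} for obstacles, and \cite[Section 2]{ACG} for barriers. We identify a minimizer with the compact domain that represents it.

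\begin{remark}
Only two derivatives of $g$ are used below. If $g$ is merely $C^2$, then frontiers are of class $W^{3,p}$ for all $p<\infty$. One then generates variations by smooth ambient vector fields, whose normal components are dense in $C^1$, and applies the implicit function theorem in $W^{2,p}$.
\end{remark}

The mass enters through the mean curvature of surfaces near infinity. Passing from $b$ to $g$ multiplies the area element of a level set of $\rho$ by $1+\frac23\mu\rho^{-3}+o(\rho^{-3})$. Differentiating in the normal direction gives
\begin{equation}\label{Hgb}
H_g=H_b-2\mu\rho^{-3}+o(\rho^{-3}).
\end{equation}
The same formula holds for \emph{nearly radial} surfaces, by which we mean surfaces whose normal and second fundamental form with respect to $b$ differ by $o(1)$ from those of the level sets of $\rho$. Indeed, at a given point $H_g-H_b$ is a locally Lipschitz function of these two data, with Lipschitz constant $O(|g-b|+|\nabla^b(g-b)|)=O(\rho^{-3})$.

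\begin{lem}\label{barrier}
If $\gen\ge1$, the end of $M$ is foliated by surfaces $S_t$ on which $\rho=t+O(1)$ and
\[ H=2+\hat kt^{-2}-2mt^{-3}+o(t^{-3}),\qquad |S_t|=|\hat\Sigma|\,t^2+O(1). \]
\end{lem}

\begin{proof}
We correct the level sets of $\rho$, as one does in constructing constant mean curvature foliations \cite{MP}. Since $\hat k\le0$ and $\mu-m$ has mean zero, there is a function $f$ of mean zero on $\hat\Sigma$ with $-\Delta_{\hat g}f-2\hat kf=2(\mu-m)$. Let $S_t=\{\rho=t+f\}$. Its area is $\int_{\hat\Sigma}(t+f)^2+o(1)$. Taking the divergence of the unit normal of this foliation, we find
\begin{align*}
H_b&=2+\hat k\rho^{-2}-\rho^{-3}\Delta_{\hat g}f+O(\rho^{-4})\\
&=2+\hat kt^{-2}+2(\mu-m)t^{-3}+O(t^{-4}).
\end{align*}
Now apply (\ref{Hgb}).
\end{proof}

Let $M_t$ be the compact region inside $S_t$, with $\partial_-M_t=\partial M$. Fix $h\in(0,2)$, and take any $t$ such that $H>h$ on $S_\tau$ for all $\tau\ge t$. A minimizer of $F_h$ in a larger region $M_{t'}$ lies in $M_t$, since its frontier cannot touch such an $S_\tau$ from the inside. Hence $F_h$ has a minimizer among all bounded subsets of $M$. Choose one and call it $\Omega_h$. From $\Omega_h\subset M_t$ and $F_h(\Omega_h)\le F_h(M_t)$ we get
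\begin{equation}\label{areabound}
P(\Omega_h)\le|S_t|\quad\text{whenever $H>h$ on $S_\tau$ for all $\tau\ge t$.}
\end{equation}
As $h>0$, the domain $\Omega_h$ contains a neighborhood of $\partial M$. Let $E_h$ be its component containing $\partial_1M$, and define
\[ \Sigma_h=\partial E_h\smallsetminus\partial M,\qquad \Sigma_0=\partial_1M,\qquad a(h)=|\Sigma_h|. \]

\subsection{Monotonicity of the Hawking mass}

We first control the topology of $\Sigma_h$. The corresponding statement in \cite{LN} is proved by minimizing in an isotopy class. We use covers instead, in the manner of \cite{Law,GSWW}.

\begin{lem}\label{topology}
Let $E\subset M$ be a compact connected domain with $\partial E=\Gamma\sqcup\Sigma$. Suppose that $\partial_1M\subset\Gamma\subset\partial M$, and that $\Sigma$ lies in the interior of $M$ and has $H>0$ for the outward normal. Then $\Sigma$ is connected, $\chi(\Sigma)\le2-2\gen$, and $\emptyset$ is the only minimizer of $F_0$ in $E$, where $\partial_-E=\Gamma$.
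\end{lem}

\begin{proof}
Let $N$ be $E$ or a connected double cover of $E$. Let $\partial_+N$ be one component of the preimage of $\Sigma$, and let $\partial_-N$ be the rest of $\partial N$. Proposition~\ref{gmt} applies with $h=0$. By (\ref{exterior}), the frontier of a minimizer has no interior component. It also avoids $\partial_+N$, so the minimizer is $\emptyset$ and $\partial_-N$ is minimal. Therefore the preimage of $\Sigma$ is the connected surface $\partial_+N$.

The case $N=E$ gives the first and last assertions. The case of double covers shows that $H^1(E;\zz_2)\to H^1(\Sigma;\zz_2)$ is injective. By Poincar\'e duality, the image of $H^1(E;\zz_2)$ in $H^1(\partial E;\zz_2)$ has half the dimension of the latter. So the Betti numbers mod $2$ satisfy
\[ b_1(\Sigma)+b_1(\Gamma)\le2b_1(E)\le2b_1(\Sigma), \]
and $b_1(\Sigma)\ge b_1(\Gamma)\ge2\gen$.
\end{proof}

Taking $E=E_h$, we see that $\chi(\Sigma_h)\le2-2\gen$, that $a(0)\le a(h)$, and that $I(1)\ge0$ holds on $\Sigma_0$ too. Integrating (\ref{gauss}) over $\Sigma_h$ now gives, for all $h\in[0,2)$,
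\begin{equation}\label{stable}
0\le I(1)\le B(h,a(h)),\quad\text{where } B(h,a):=4\pi(1-\gen)+\tfrac34(4-h^2)a.
\end{equation}

The next lemma is the main step.

\begin{lem}\label{growth}
If $0<h<k<2$, then $\Omega_h\subset\Omega_k$ and
\begin{equation}\label{jump}
a(k)-a(h)\ge h\,|E_k\smallsetminus\Omega_h|.
\end{equation}
In particular, $a$ is nondecreasing. If $a$ is differentiable at $k$, then
\begin{equation}\label{derivative}
a'(k)\ge k\left(2\int_{\Sigma_k}u-I(u)\right)\quad\text{for all positive }u\in C^1(\Sigma_k).
\end{equation}
\end{lem}

\begin{proof}
The nesting is classical (compare \cite{BGT}). Submodularity of the perimeter gives
\[ F_h(\Omega_h\cap\Omega_k)+F_k(\Omega_h\cup\Omega_k)\le F_h(\Omega_h)+F_k(\Omega_k)-(k-h)|\Omega_h\smallsetminus\Omega_k|, \]
and minimality forces the last term to vanish.

Now fix $k$ and work in $N=E_k$, with $\partial_+N=\Sigma_k$. For $0<h\le k$, the set $U_h=\Omega_h\cap E_k$ is a union of components of $\Omega_h$, one of which is $E_h$. It minimizes $F_h$ in $E_k$, because the rest of $\Omega_h$ lies at positive distance from $E_k$. The inequalities $F_h(U_h)\le F_h(E_k)$ and $a(h)\le P(U_h)$ give (\ref{jump}).

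The function $\phi(h)=F_h(U_h)$ is a minimum of affine functions of $h$ with bounded slopes. So it is Lipschitz, and $\phi'(h)=-|U_h|$ almost everywhere. By (\ref{jump}),
\begin{align*}
\phi(k-\eps)&=F_{k-\eps}(E_k)-\int_{k-\eps}^k|E_k\smallsetminus\Omega_h|\,dh\\
&\ge F_{k-\eps}(E_k)-\frac{a'(k)}{2k}\eps^2+o(\eps^2).
\end{align*}
On the other hand, let $E^\eps\subset E_k$ be obtained by moving $\Sigma_k$ inward for time $\eps$ with initial speed $u$. Then
\begin{align*}
\phi(k-\eps)&\le F_k(E^\eps)+\eps|E^\eps|\\
&=F_{k-\eps}(E_k)+\eps^2\left(\tfrac12I(u)-\int_{\Sigma_k}u\right)+o(\eps^2).
\end{align*}
Comparing the two estimates proves (\ref{derivative}).
\end{proof}

We have $m_H(\Sigma_h)=\MM(h,a(h))$, where
\begin{equation}\label{dM}
\MM(h,a)=\sqrt{\frac a{16\pi}}\left(1-\gen+\frac{(4-h^2)a}{16\pi}\right),
\quad d\MM=\frac{B\,da-ha^2\,dh}{8\pi\sqrt{16\pi a}}.
\end{equation}
Since $B$ increases with $a$, it follows from (\ref{stable}) that
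\begin{equation}\label{increasing}
\MM(h,\cdot)\text{ is increasing on }[a(h),\infty).
\end{equation}

\begin{cor}[Monotonicity]\label{monotone}
$m_H(\Sigma_h)$ is nondecreasing on $[0,2)$.
\end{cor}

\begin{proof}
Suppose that $a$ is differentiable at $h>0$. Taking $u$ to be a constant $\lambda>0$ in (\ref{derivative}) and using (\ref{stable}), we get $a'\ge h(2\lambda a-\lambda^2B)$. As $\lambda$ is arbitrary, $B>0$, and the choice $\lambda=a/B$ gives $Ba'\ge ha^2$. By (\ref{dM}), the derivative of $m_H(\Sigma_h)$ is nonnegative almost everywhere.

Next, for $h<k$ in a compact subinterval of $[0,2)$, (\ref{increasing}) gives
\[ m_H(\Sigma_k)-m_H(\Sigma_h)\ge\MM(k,a(k))-\MM(h,a(k))\ge-C(k-h). \]
So $m_H(\Sigma_h)+Ch$ is nondecreasing, and its derivative is at least $C$ almost everywhere. The increment of a nondecreasing function is at least the integral of its derivative, and the result follows.
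\end{proof}

\subsection{The limit as $h\to2$}

By the Gauss--Bonnet theorem, $4\pi(1-\gen)=\hat k|\hat\Sigma|$. Hence
\begin{equation}\label{radius}
\MM\big(h,|\hat\Sigma|r^2\big)=\tfrac12\gamma r\left(\hat k+\big(1-\tfrac14h^2\big)r^2\right).
\end{equation}

\begin{lem}\label{limit}
If $\gen\ge1$, then $\lim_{h\to2}m_H(\Sigma_h)\le\gamma m$.
\end{lem}

\begin{proof}
Choose $m'>m$, with $m'>0$ in case $\gen=1$. For large $t$, the function $h(t)=2+\hat kt^{-2}-2m't^{-3}$ increases to $2$. (This is what fails when $\gen=0$.) By Lemma~\ref{barrier}, we have $H>h(\tau)\ge h(t)$ on $S_\tau$ for all $\tau\ge t$. So (\ref{areabound}) gives $a(h(t))\le|S_t|$. Using (\ref{increasing}), and then (\ref{radius}) with $r^2=t^2+O(1)$, we obtain
\[ m_H(\Sigma_{h(t)})\le\MM(h(t),|S_t|)=\gamma m'+O(t^{-1}). \]
If $\gen=1$, Corollary~\ref{monotone} now shows that $\gamma m'\ge m_H(\Sigma_0)>0$ for every $m'>\max\{m,0\}$, and so $m>0$. Thus in all cases we may let $m'$ decrease to~$m$.
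\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Corollary \ref{monotone} and Lemma \ref{limit} give $m_H(\partial_1M)\le\gamma m$, which is (\ref{penrose}).

Suppose that equality holds, so that $\MM(h,a(h))=\MM(0,A)=\gamma m$ for all $h$. We prove rigidity in three steps.

\emph{Each $\Sigma_h$ with $h>0$ is umbilic, and $q>0$ and $K$ are constant on it.} If $B(h,a(h))$ vanished, then $a(h)$ would minimize $\MM(h,\cdot)$, giving the contradiction $\gamma m\le\MM(h,A)<\MM(0,A)$. So $a(h)$ is the unique solution of $\MM(h,a)=\gamma m$ with $B>0$. It is therefore smooth on $(0,2)$, with $Ba'=ha^2$. Consequently, for $u=a/B$ both inequalities in
\[ \frac{a'}h\ge2\int_{\Sigma_h}u-I(u)\ge\frac{a^2}B \]
are equalities. The second says that $I(1)=B$, so $\mathring\II=0$ and $R=-6$ on $\Sigma_h$, and $\chi(\Sigma_h)=2-2\gen$. By (\ref{derivative}), the first says that the constant $u$ maximizes $2\int u-I(u)$ among positive functions, so $qu=1$. Then $K$ is constant by (\ref{gauss}).

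\emph{$\Sigma_h$ depends continuously on $h\in[0,2)$ in $C^2$.} Fix $h>0$. As $k\uparrow h$ and as $k\downarrow h$, the sets $\Omega_k$ converge monotonically to limits $\Omega^-\subset\Omega_h\subset\Omega^+$, to which Proposition~\ref{gmt}(ii) applies. Let $E^-\subset E_h\subset E^+$ be their components containing $\partial_1M$. By (\ref{jump}) and the continuity of $a$, we have $|E^+\smallsetminus\Omega^-|=0$. Hence $E^-=E_h=E^+$, and $\Sigma_k\to\Sigma_h$. As $k\downarrow0$, the sets $\Omega_k$ converge to a minimizer of $F_0$ in some $M_t$. This minimizer is $\emptyset$ by Lemma~\ref{topology}, so $\Sigma_k\to\partial_1M$.

\emph{$M$ is a Kottler space.} For $h>0$ the Jacobi operator $-\Delta+q$ of $\Sigma_h$ is invertible. By the implicit function theorem and the previous step, the $\Sigma_h$ form a $C^1$ family whose normal speed solves $(-\Delta+q)u=1$. This speed is the constant $1/q$. The $\Sigma_h$ are thus parallel umbilic surfaces, and on the region that they sweep out,
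\[ g=ds^2+r(s)^2g_0,\qquad h=2r'/r. \]
Normalize $r$ by $a=|\hat\Sigma|r^2$. Then $g_0$ has constant curvature $\hat k$, and by (\ref{radius}) the equation $\MM=\gamma m$ reads $r'=V(r)$. As $h\to0$, the radius $r$ tends to a positive zero of $V$. As $h\to2$ it tends to infinity; this follows from $B\ge0$ if $\gen>1$, and from $\MM=\gamma m>0$ if $\gen=1$. So $\bigcup_{0\le h<2}\Sigma_h$ is an open subset of $M$ isometric to the Kottler space with infinity $g_0$ and mass $m$. Being complete, it is all of $M$.

Finally, we identify $g_0$. The mean curvature $h=2V(r)/r$ has the same expansion in $r$ as that of $S_t$ has in $t$. Comparing mean curvatures at the points where $\Sigma_h$ touches the innermost and the outermost $S_t$ that it meets, we find that $\rho/r\to1$ at infinity. So the metrics $\rho^{-2}g$ and $r^{-2}g$ on the end agree up to a factor tending to $1$, and the boundaries at infinity of their completions are isometric. These boundaries are $(\hat\Sigma,\hat g)$ and $(\partial_1M,g_0)$.
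\end{proof}

\section{The case of genus zero: Proof of Theorem \ref{sphere}}\label{sec.sphere}

Assume the hypotheses of Theorem \ref{sphere}, and suppose that $\mu\le0$. We will place a large part of $M$ in a hyperbolic cusp and apply Proposition~\ref{gmt} once, with $h$ slightly larger than $2$. We first use the boundary to make the sign of the mass aspect strict.

\begin{lem}\label{conformal}
There are $\delta>0$ and a metric $g'$ on $M$ with $R_{g'}\ge-6$ and with $H<2$ on $\partial M$, such that $g'-b$ and its first two derivatives are $O(\rho^{-3})$, and such that on nearly radial surfaces
\[ H_{g'}\ge H_b+(8\delta+o(1))\rho^{-3}. \]
\end{lem}

\begin{proof}
There is a smooth positive function $\psi$ on $M$ that equals $\rho$ near infinity and has no critical points. To obtain it, attach a collar to $\partial M$, extend $\rho$ to a positive function with finitely many critical points, and move these into the collar by a compactly supported diffeomorphism.

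Since $\Delta\rho^{-p}=p(p-2)\rho^{-p}+O(\rho^{-p-2})$, there is a $t_0$ such that $(\Delta-3)(\psi^{-3}+\psi^{-4})\ge\psi^{-4}$ where $\psi\ge t_0-1$. Since $\nabla\psi\ne0$, for large $n$ we have $(\Delta-3)(t_0-\psi)^n>0$ where $\psi<t_0$. So for large $\Lambda$, the function
\[ u=\psi^{-3}+\psi^{-4}+\Lambda(t_0-\psi)_+^n \]
satisfies $\Delta u-3u\ge\psi^{-4}$ on all of $M$. Let $g'=e^{-2\delta u}g$. Because $|\nabla u|^2=O(\psi^{-6})$, for small $\delta>0$ we have
\begin{align*}
e^{-2\delta u}(R_{g'}+6)&=R+6e^{-2\delta u}+4\delta\Delta u-2\delta^2|\nabla u|^2\\
&\ge4\delta(\Delta u-3u)-2\delta^2|\nabla u|^2\ge0.
\end{align*}
The claims about mean curvature follow from $H_{g'}=e^{\delta u}(H_g-2\delta\,\partial_\nu u)$, together with (\ref{Hgb}) and $\mu\le0$.
\end{proof}

Identify the end of $M$ with the complement of a ball about $(0,1)$ in the upper half-space $\{(x,z)\in\rr^2\times(0,\infty)\}$, so that
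\[ b=\frac{|dx|^2+dz^2}{z^2},\qquad\sqrt{1+\rho^2}=\frac{\jx^2+z^2}{2z},\qquad\jx:=\sqrt{1+|x|^2}. \]
The direction of $\nabla\rho$ is within angle $O(z)$ of $-\partial_z$, uniformly in $x$. Hence the graphs $z=\eps e^{w(x)}$ with $\|w\|_{C^2}\le1$, oriented by the downward normal, are uniformly nearly radial as $\eps\to0$. On them $\rho$ is comparable to $\jx^2/\eps$. Fix $\eps$ so small that every such graph satisfies
\begin{equation}\label{gain}
H_{g'}\ge H_b+c\jx^{-6}.
\end{equation}
Here and below, $c$ and $C$ are positive constants that do not depend on the large parameter $L$ introduced next.

Let $\eta$ be a fixed cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $g_L=b+\eta(|(x,z)|/L)(g'-b)$ on the end, and $g_L=g'$ elsewhere. The first two $b$-derivatives of the cutoff factor are bounded independently of $L$, and $\rho\ge cL$ where $|(x,z)|\ge L$. Therefore
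\begin{equation}\label{loss}
R_{g_L}\ge-6-CL^{-3}.
\end{equation}
Discard the part of the end where $x\notin[-3L,3L]^2$ and identify opposite sides, near which $g_L=b$. The coordinate $x$ now takes values in $\mathbb T=\rr^2/6L\zz^2$.

\begin{lem}\label{torus}
For large $L$ there is a graph $T=\{z=\eps e^{w(x)}\}$ over $\mathbb T$, with $\|w\|_{C^2}\le1$, on which $H_{g_L}>2+cL^{-5/2}$.
\end{lem}

\begin{proof}
The Green's function of the torus $\rr^2/6\zz^2$ has the form $G(y)-\log|y|$, where $G$ is smooth on $[-3,3]^2$ and $\Delta G$ is a positive constant. Fix a smooth function $\ell$ on $\rr^2$ that equals $\log|x|$ for $|x|\ge1$. Then
\[ w(x)=L^{-1/2}\big(G(x/L)-\ell(x)\big) \]
is smooth on $\mathbb T$. It satisfies $|w|\le CL^{-1/2}\log L$ and $|D^jw|\le CL^{-1/2}\jx^{-j}$ for $j=1,2$. With $\zeta=\eps e^w$ and $W=\sqrt{1+|D\zeta|^2}$, the graph has
\[ H_b=\frac2W+\zeta\Div\frac{D\zeta}W=2+\zeta^2\Delta w+O\big(L^{-3/2}\jx^{-4}\big). \]
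On the part of $T$ where $g_L\ne g'$ we have $\rho\ge cL^2$, so $H_{g_L}\ge H_{g'}-CL^{-6}$ everywhere on $T$. Together with (\ref{gain}), this gives
\[ H_{g_L}-2\ge c\big(\jx^{-6}+L^{-5/2}\big)-C\big(L^{-1/2}|\Delta\ell|+L^{-3/2}\jx^{-4}+L^{-6}\big). \]
Now $\Delta\ell$ is supported in the unit disk, and $\jx^{-6}+L^{-5/2}\ge L^{-5/6}\jx^{-4}$ by Young's inequality. So the positive terms absorb the negative ones when $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Let $N$ be the compact region between $T$ and $\{z=3L\}$, with the metric $g_L$. Take $\partial_+N=T$ and $\partial_-N=\partial M\cup\{z=3L\}$, so that $H\le2$ on $\partial_-N$. Proposition~\ref{gmt} applies with the value $h=2+cL^{-5/2}$ from Lemma~\ref{torus}. Let $\Sigma$ be the frontier of a minimizer. By (\ref{gauss}) and (\ref{loss}), each component $\Sigma'$ of $\Sigma$ satisfies
\[ 0\le I(1)\le2\pi\chi(\Sigma')-\big(3cL^{-5/2}-CL^{-3}\big)|\Sigma'|. \]
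For large $L$ this forces $\chi(\Sigma')>0$, so $\Sigma'$ has finite fundamental group.

Extend the $\rr^2$-valued coordinate $x$ continuously over the compact core of $M$. We obtain a map $N\to\mathbb T$ that restricts to a homeomorphism on $T$. Since $\Sigma$ and $T$ together bound a region, the map has degree $1$ mod $2$ on $\Sigma$. But on each component of $\Sigma$ it lifts to $\rr^2$, and so has degree $0$. This contradiction shows that $\bar m>0$.
\end{proof}

\end{document}
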